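\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\sM}{\mathsf M}
\newcommand{\sK}{\mathsf K}
\newcommand{\one}{\mathbf 1}
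\newcommand{\bxi}{\langle\xi\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\teta}{\widetilde\eta}
\newcommand{\Err}{\operatorname{Err}}

\title[A viscous vortex ring on the diffusive time scale]
{Sharp dynamics of a viscous vortex ring\\ up to the diffusive time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the axisymmetric Navier--Stokes flow without swirl whose initial
vorticity is a circular filament of radius $r_0$ and circulation $\Gamma$, and
put $\ve=\sqrt{\nu t}/r_0$. We show that, at every time and every Reynolds
number, the relative $L^1$ distance from the vorticity to a translating Gaussian
is comparable to $\min\{\ve,1\}$, and that the translation speed obeys the
Kelvin--Saffman formula up to $O(\Gamma\ve^2/r_0)$. All constants are absolute.
This extends a theorem of P.~Zhang and Y.~Zhang to the diffusive time scale and
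removes its logarithmic loss. At large Reynolds number we also identify the
$\ve^2$ term of the speed, which Fukumoto and Moffatt had studied formally. It
follows that the uncorrected Kelvin--Saffman trajectory locates the core exactly
as long as $t\ll T_{\rm adv}(\Gamma/\nu)^{1/3}$. The proof combines sharp $L^p$
bounds for the relative vorticity with a nonlinear energy--Casimir inequality.
\end{abstract}
\maketitle

\section{Introduction}

A thin vortex ring in a slightly viscous fluid travels a great many radii before
diffusion destroys its core. We ask whether the classical picture, a Gaussian
core moving at an explicit speed, is correct during the whole of this lifetime,
and how accurate it is. For axisymmetric flows without swirl, the azimuthal
vorticity and the stream function solve
\begin{equation}\label{NS}
\p_t\omega_\theta+\Big\{\varphi,\frac{\omega_\theta}r\Big\}
=\nu\Big((\p_r^2+\p_z^2)\omega_\theta+\p_r\frac{\omega_\theta}r\Big),
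\qquad
-\p_r\frac{\p_r\varphi}r-\frac{\p_z^2\varphi}r=\omega_\theta
\end{equation}
in $\HH=(0,\infty)\times\R$, where $\{f,g\}=\p_rf\,\p_zg-\p_zf\,\p_rg$. On the
axis $\omega_\theta=\varphi=\p_r\varphi=0$, and the velocity
$u=r^{-1}(-\p_z\varphi,\p_r\varphi)$ vanishes at infinity. Throughout,
$\omega_\theta$ is the unique mild solution \cite{FS,GS19} with
\[
\omega_\theta(0)=\Gamma\delta_{(r_0,z_0)},\qquad \Gamma>0,\quad (r_0,z_0)\in\HH .
\]
The Reynolds number, the aspect ratio and the two natural times are
\[
R=\frac\Gamma\nu,\qquad \ve=\frac{\sqrt{\nu t}}{r_0},\qquad
T_{\rm adv}=\frac{r_0^2}\Gamma,\qquad T_{\rm dif}=\frac{r_0^2}\nu=RT_{\rm adv}.
\]
With $G_s(x)=(4\pi s)^{-1}e^{-|x|^2/4s}$, the error of the Gaussian
approximation centred at height $z_1$ is
\[
\Err(t,z_1)=\int_\HH\big|\Gamma^{-1}\omega_\theta(t,r,z)
-G_{\nu t}(r-r_0,z-z_1)\big|\dd r\dd z .
\]

\subsection{Formal asymptotics for viscous rings}
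Saffman \cite{Sa} deduced the speed of a ring with Gaussian core from its kinetic
energy. The result is the Kelvin--Saffman formula
\begin{equation}\label{KS}
V(t)=\frac\Gamma{4\pi r_0}\Big(\log\frac1\ve+\frac32\log2+\frac{\gamma_E-1}2\Big),
\end{equation}
where $\gamma_E$ is Euler's constant. Fukumoto and Moffatt \cite{FM00,FM08}
carried the formal expansion further. For large $R$ they predicted that the next
term inside the bracket is about $-3.6716\,\ve^2$, with no logarithm.

\subsection{Rigorous long-time dynamics}
Gallay and \v Sver\'ak \cite{GS24} proved the bound $\Err\le C\ve$ along a
corrected trajectory, for large $R$ and $t\le T_{\rm adv}R^\sigma$ with a small
$\sigma>0$. They conjectured that exponents close to $1$ are admissible. Zhang
and Zhang \cite{ZZ} recently confirmed this. For each fixed $s<1$ and $R$ large
depending on $s$, they obtain
\begin{equation}\label{ZZ}
\Err(t,\bar z_a(t))\le C_s\,\ve|\log\ve|^{N},\qquad
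\dot{\bar z}_a=V+O\big(\Gamma r_0^{-1}\ve^{1-}\big),\qquad t\le T_{\rm adv}R^s .
\end{equation}
To our knowledge this is the best previous result. Analogous theorems hold for
planar dipoles \cite{DG} and vortex crystals \cite{DD}. These proofs linearize
around an approximate solution of some order $M$. Its residual contains a term of
size $R\ve^{M+1}$, which is not small when $\ve$ is fixed and $R\to\infty$. Dolce
and Donati \cite[Remark 1.3]{DD} point out, in their setting, that the endpoint
$s=1$ should require different ideas.

For the Euler equations, conservation of energy and impulse keeps a thin ring
concentrated. This idea goes back to Benedetto, Caglioti and Marchioro
\cite{BCM}. Guo, Jeong and Zhao \cite{GJZ} obtained concentration and the leading
logarithm of the speed for all times, and Abe and Woo \cite{AW} derived the speed
of steady rings from an energy--Casimir principle. Our argument is of this
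variational type, although energy and Casimirs are far from conserved here.

\subsection{Main results}

\begin{Theorem}\label{T1}
There are absolute constants $c,C>0$ with the following property. For all
$\Gamma,\nu>0$ and $(r_0,z_0)\in\HH$ there is
$\bar z\in C([0,\infty))\cap C^1((0,\infty))$ with $\bar z(0)=z_0$ such that, for
every $t>0$,
\begin{gather}
c\min\{\ve,1\}\le\inf_{z_1\in\R}\Err(t,z_1)\le\Err(t,\bar z(t))\le C\min\{\ve,1\},
\label{T1a}\\
|\dot{\bar z}(t)-V(t)|\le C\,\frac\Gamma{r_0}\,\ve^2 .\label{T1b}
\end{gather}
\end{Theorem}

The second theorem gives the next term of both expansions. Let $m(a)=1-e^{-a}$
and define $d\in C^\infty([0,\infty))$ by
\begin{equation}\label{ddef}
d'(a)=-2-\frac1{m(a)^2}\int_0^a\frac{m(s)^2}s\dd s,\qquad
\int_0^\infty a\,d(a)e^{-a}\dd a=-3 .
\end{equation}
Set
\begin{equation}\label{cdef}
\begin{gathered}
\gamma(p)=p\int_0^\infty a\Big(d(a)+\frac a2d'(a)^2\Big)e^{-pa}\dd a,\qquad
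j_*=\frac32+4\int_0^\infty a\,d(a)e^{-2a}\dd a,\\
c_*=\int_1^2\frac{p+2}{p^2}\,\gamma(p)\dd p-2j_* .
\end{gathered}
\end{equation}

\begin{Theorem}\label{T2}
The constant $c_*$ is positive. As $\ve+R^{-1}\to0$, with no relation imposed
between $\ve$ and $R$, the trajectory constructed for Theorem~\ref{T1} satisfies
\begin{equation}\label{T2a}
\dot{\bar z}(t)=V(t)-\frac\Gamma{4\pi r_0}\big(c_*+o(1)\big)\ve^2 .
\end{equation}
Moreover, with $X=(r-r_0,z-\bar z(t))$,
\begin{equation}\label{T2b}
\int_\HH\Big|\frac{\omega_\theta}\Gamma-G_{\nu t}(X)
\Big[1+\frac{r-r_0}{r_0}\Big(1+\frac12d\Big(\frac{|X|^2}{4\nu t}\Big)\Big)\Big]
\Big|\dd r\dd z=o(\ve).
\end{equation}
\end{Theorem}

Together, the theorems determine the error of the fully explicit approximation.

\begin{Corollary}\label{C3}
Let $z_{\rm KS}(t)=z_0+\int_0^tV$. There are absolute constants $c,C>0$ such
that, for all $\Gamma,\nu,r_0,t>0$,
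\[
c\min\{1,\ve+R\ve^3\}\le\Err(t,z_{\rm KS}(t))\le C\min\{1,\ve+R\ve^3\}.
\]
\end{Corollary}

\begin{Remark}
Theorem~\ref{T1} gives \eqref{ZZ} with $s=1$, $N=0$, speed error $O(\ve^2)$ and
no restriction on $R$. The upper bound in \eqref{T1a} is informative up to a
small fixed multiple of $T_{\rm dif}$. By the lower bound, neither this range nor
the rate can be improved, and \eqref{T2a} shows that \eqref{T1b} is sharp. Since
$R\ve^3=R^{-1/2}(t/T_{\rm adv})^{3/2}$, for large $R$ the error along
$z_{\rm KS}$ is small if and only if $t\ll T_{\rm adv}R^{1/3}$.
\end{Remark}

\begin{Remark}
A rough quadrature of \eqref{cdef} gives $c_*\approx3.67$, in agreement with
\cite{FM08}. Only $c_*>0$ is proved and used. Our $\bar z$ is a localized
centroid of the solution, whereas $\bar z_a$ is a finite expansion. We do not
extend the expansions of arbitrary order or the weighted $L^2$ estimates of
\cite{ZZ} beyond their range $s<1$.
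\end{Remark}

\subsection{Proof strategy and new ingredients}
The stability argument uses only mass, impulse, energy and Casimirs. These are
Euler invariants, so $R$ does not appear in their balance laws.

\smallskip\noindent\textbf{Step 1. Sharp one-sided bounds.}
We show that the $L^p$ norms of $\omega_\theta/r$, $1\le p\le2$, exceed those of
the Gaussian by a relative error of order at most $(p-1)\ve^2$. For this we adapt
the logarithmic Sobolev argument with a moving exponent, due to Gross \cite{Gr}
and applied to planar Navier--Stokes flows by Carlen and Loss \cite{CL}. The case
$p=2$ limits the dissipation, and so bounds the energy from below.

\smallskip\noindent\textbf{Step 2. A nonlinear energy--Casimir inequality.}
The Casimir that makes the Gaussian a critical point in Arnold's method (see
\cite{GSA}) is, up to the mass, a positive superposition of the integrals
$\int f^p$ with $1<p\le2$. Step~1 therefore bounds it from above. We show that a
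profile with this much energy and this little Casimir is $O(\ve)$-close to the
Gaussian. The coercivity of the second variation is taken from \cite{GSA,GS24}.
Vorticity outside the core is controlled because its removal costs an energy of
order $\log(1/\ve)$ per unit mass.

\smallskip\noindent\textbf{Step 3. The speed.}
We choose the centroid so that its velocity is expressed by the energy kernel and
its derivative under dilations. This is a localized variant of the
Helmholtz--Lamb identity used in \cite{Sa}.

\smallskip\noindent\textbf{Step 4. The next order.}
For large $R$, averaging in time identifies the weak limit of the odd part of the
first correction. With this information the bounds of Steps 1 and 2 match at
order $\ve^2$, which forces strong convergence.

\subsection{Notation}
Constants $c,C$ and the symbols $O(\cdot)$ are absolute unless a subscript
indicates otherwise. In Sections~\ref{S2}--\ref{S4}, $o(\cdot)$ refers to
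$\ve\to0$, uniformly in $R$. We write $\tau=\ve^2$ and $\beta=\log(1/\ve)$.

On $\R^2$ we use the measure $\mathrm d\mu=\mathrm d\xi/4\pi$, with scalar
product $\ip\cdot\cdot$ and norm $\|\cdot\|_2$, and we put
\[
a=\frac{|\xi|^2}4,\qquad g=e^{-a},\qquad W=\frac{e^a-1}a,\qquad
\Psi_0=-\int_0^a\frac{m(s)}s\dd s .
\]
For radial integrands $\mathrm d\mu=\mathrm da$. Let
$Uv(\xi)=-2\int\log|\xi-\xi'|\,v(\xi')\dd\mu(\xi')$. Then $-\Delta Uv=v$, and
$Ug-\Psi_0$ is constant. Finally, $\bxi=(1+|\xi|^2)^{1/2}$ and
\begin{gather*}
\|v\|_*=\int\bxi^{9/8}|v|\dd\mu,\qquad \|v\|_W^2=\ip{Wv}v,\qquad
\sM(v)=|\ip1v|+|\ip{\xi_1}v|+|\ip{\xi_2}v|,\\
\cQ[v]=\tfrac12\ip{Uv}v,\qquad \cH[v]=\tfrac12\|v\|_W^2-\cQ[v].
\end{gather*}

\section{Vorticity formulation and basic identities}\label{S2}

\subsection{Balance laws}
We take $z_0=0$, measure lengths in units of $r_0$ and vorticity in units of
$\Gamma/r_0^2$, and use $\tau$ as time. The rescaled vorticity $\omega(\tau,x)$,
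$x=(r,z)$, starts from the unit mass at $x_0=(1,0)$. Set $q=\omega/r$ and
$y=(r^2-1)/2$. Then $\omega\dd x=q\dd y\dd z$, and \eqref{NS} reads
\begin{equation}\label{qeq}
\p_\tau q+R(\p_y\varphi\,\p_zq-\p_z\varphi\,\p_yq)=\p_y^2(r^2q)+\p_z^2q,
\qquad -(\p_y^2+r^{-2}\p_z^2)\varphi=q .
\end{equation}
The Biot--Savart law is
\[
\varphi(x)=\frac1{2\pi}\int_\HH k(x,x')\omega(x')\dd x',\qquad
k(x,x')=\sqrt{rr'}\,F\Big(\frac{|x-x'|^2}{rr'}\Big).
\]
Here $F$ is smooth and positive, $F(s)+|sF'(s)|\le Cs^{-3/2}$ for $s\ge1$, and
\begin{equation}\label{Fexp}
F(s)=\Big(1+\frac3{16}s+\dots\Big)\log\frac8{\sqrt s}+(-2+\dots),\qquad 0<s<4,
\end{equation}
with two convergent power series in $s$; see \cite[Sections 2 and 3]{GS24}.

We use the following facts from \cite{GS19}. For (F3) see Section~4 there, or
\cite[(6.4)]{ZZ}.
\begin{itemize}
\item[(F1)] $\omega>0$, $\int\omega\dd x\le1$ and $\int r^2\omega\dd x=1$.
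\item[(F2)] For $\tau\le1$, $\omega\le C_R\tau^{-1}e^{-|x-x_0|^2/8\tau}$ and
$|u|\le C_R\tau^{-1/2}$. All derivatives of the three-dimensional velocity are
bounded on compact intervals of positive times.
\item[(F3)] $\int_\HH|\omega-G_\tau(x-x_0)|^2\,G_\tau(x-x_0)^{-1}\dd x
\le C_R\tau\beta^2$ for $\tau$ small depending on $R$.
\end{itemize}
By (F2) and interpolation, $q$ and its derivatives have Gaussian decay, locally
uniformly in $\tau\in(0,1]$. This justifies the integrations by parts below. The
constants $C_R$ are otherwise used only to start a continuity argument.

The energy $E=\iint k\,\omega\,\omega=\|u\|_{L^2(\R^3)}^2$ satisfies
\begin{equation}\label{Ediss}
E'(\tau)=-4\pi\int r^2q^2\dd y\dd z .
\end{equation}
Since $\p_y^2(r^2q)=\p_y(r^2\p_yq)+2\p_yq$, for $\Theta(q)=(q-\lambda)_+^p$ with
$\lambda\ge0$ and $p>1$ we have
\begin{equation}\label{Cas}
\frac{\mathrm d}{\mathrm d\tau}\int\Theta(q)\dd y\dd z
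\le-\int\Theta''(q)|\nabla_xq|^2\dd y\dd z .
\end{equation}
The term dropped here is $-2\int\Theta(q)|_{r=0}\dd z$.

\subsection{The centroid and moving coordinates}
Fix $\zeta(y,z)=\zeta_1(y)\zeta_2(z)$ as follows. The function
$\zeta_1\in C_c^\infty(-\frac14,\frac14)$ is nonnegative and equals $1+y/2$ near
$0$. The function $\zeta_2$ is smooth, odd, nondecreasing, equal to $z$ near $0$
and constant for large $z$. Define $Z(\tau)$ by
\begin{equation}\label{Zdef}
\int_\HH\zeta(y,z-Z)\,\omega\dd x=0 .
\end{equation}
The integral changes sign and has a strictly negative $Z$-derivative. Hence $Z$
is unique and of class $C^1$. Put $S=4\pi Z'/R$. Differentiating \eqref{Zdef} and
symmetrizing the transport term gives
\begin{equation}\label{Seq}
S\int\p_z\zeta\;\omega\dd x=\iint h\,\omega\,\omega
+\frac{4\pi}R\int(r^2\p_y^2\zeta+\p_z^2\zeta)\,\omega\dd x,\qquad
h=(\mathcal V+\mathcal V')k .
\end{equation}
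Here $\zeta$ is evaluated at $(y,z-Z)$, the vector field
$\mathcal V=\p_z\zeta\,\p_y-\p_y\zeta\,\p_z$ acts on $x$, and $\mathcal V'$ is
the same field acting on $x'$. The physical speed is $\Gamma S/(4\pi r_0)$, so
\eqref{KS} corresponds to
\[
S=E_0+\frac32,\qquad E_0=\beta+\frac32\log2+\frac{\gamma_E}2-2 .
\]

We introduce
\[
\xi=\frac{(y,z-Z)}\ve,\qquad \hat\xi=\frac{(r-1,z-Z)}\ve,\qquad
f=4\pi\tau q,\qquad \Psi=4\pi\varphi=2\int kf\dd\mu .
\]
Thus $r^2=1+2\ve\xi_1$, $\xi_1=\hat\xi_1+\frac\ve2\hat\xi_1^2$ and
$\omega\dd x=f\dd\mu$. With brackets now taken in $\xi$, \eqref{qeq} becomes
\begin{equation}\label{feq}
\tau\p_\tau f+\frac R{4\pi}\{\Psi-\ve S\xi_1,f\}=\cL_\ve f,\qquad
-(\p_1^2+r^{-2}\p_2^2)\Psi=f,
\end{equation}
where $\cL_\ve f=\p_1^2(r^2f)+\p_2^2f+\frac12\operatorname{div}(\xi f)$.

The \emph{core} is the disc $D=\{|\xi|\le\ve^{-3/4}\}$. For small $\ve$ we have
$\zeta=(1+y/2)(z-Z)$ on $D$.

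\subsection{Expansion of the kernels}
We have $r-r'=2(y-y')/(r+r')$. By \eqref{Fexp}, on $D\times D$,
\[
k=A(\ve\xi,\ve\xi')\big(\beta-\log|\xi-\xi'|\big)+B(\ve\xi,\ve\xi',\mathbf n),
\qquad \mathbf n=\frac{\xi-\xi'}{|\xi-\xi'|},
\]
with $A,B$ smooth and independent of $\ve$. Let
$\varrho=\bxi+\langle\xi'\rangle$ and $\sK=\varrho\,(1+|\log|\xi-\xi'||)$.
Taylor's formula, with $\sqrt r=1+\frac12y-\frac38y^2+\dots$, gives
\begin{equation}\label{kexp}
k=\beta\Big(1+\frac\ve2(\xi_1+\xi_1')+\tau A_2\Big)+k_0+\ve k_1+\tau k_2
+O(\ve^3\beta\varrho^2\sK).
\end{equation}
Here $k_2$ is independent of $\ve$, $|k_2|\le C\varrho\sK$, and
\begin{gather*}
k_0=\log\frac8{|\xi-\xi'|}-2,\qquad
k_1=\frac{\xi_1+\xi_1'}2\,(k_0+1+\mathbf n_1^2),\\
A_2=-\tfrac38(\xi_1^2+\xi_1'^2)+\tfrac14\xi_1\xi_1'+\tfrac3{16}|\xi-\xi'|^2 .
\end{gather*}
Under $g\dd\mu\otimes g\dd\mu$ the four coordinates are independent with variance
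$2$, and $|\xi-\xi'|^2/8$ is a standard exponential variable. Therefore
\begin{equation}\label{means}
\iint k_0\,gg=E_0-\beta,\qquad \iint k_1\,gg=0,\qquad \iint A_2\,gg=0 .
\end{equation}
We put $\bar k_2=\iint k_2\,gg$ and $\psi_1=2\int k_1(\cdot,\xi')g(\xi')\dd\mu(\xi')$.
The function $\psi_1$ is odd in $\xi_1$. Splitting the integral at $|\xi-\xi'|=1$
shows that
\begin{equation}\label{bil}
\int\sK(\xi,\xi')|v(\xi')|\dd\mu(\xi')\le C\bxi^{9/8}(\|v\|_*+\|v\|_2).
\end{equation}
In particular $|\psi_1|\le C\bxi^{9/8}$.

On $D$ we have
$\mathcal V=r\p_r+(z-Z)\p_z-\frac32\,\xi\cdot\nabla_\xi$. Since $k$ is
homogeneous of degree one in $(r,r',z-z')$,
\begin{equation}\label{hk}
h=k-\tfrac32(\xi\cdot\nabla_\xi+\xi'\cdot\nabla_{\xi'})k
=k-\tfrac32\,\ve\p_\ve k\qquad\text{on }D\times D .
\end{equation}
This identity is the reason for the weight $1+y/2$. It yields
\begin{equation}\label{hexp}
\begin{split}
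h={}&\beta\Big(1-\frac\ve4(\xi_1+\xi_1')-2\tau A_2\Big)+k_0+\frac32
+\ve\Big(\frac34(\xi_1+\xi_1')-\frac{k_1}2\Big)\\
&+\tau\Big(\frac32A_2-2k_2\Big)+O(\ve^3\beta\varrho^2\sK).
\end{split}
\end{equation}

Globally, $h$ vanishes unless one of its arguments lies in the strip
$|y|\le\frac14$, and
\begin{equation}\label{hglob}
|h(x,x')|\le C\big(1+\log_+|x-x'|^{-1}\big).
\end{equation}
For $|x-x'|\le\frac1{10}$ this follows from \eqref{Fexp}, because $\mathcal V$ is
bounded and Lipschitz. If $x$ is in the strip and $|x-x'|\ge\frac1{10}$, then
$s=|x-x'|^2/(rr')$ satisfies $s\ge c(1+r')$ and $|\nabla_xs|\le Cs$. Hence
$|\nabla_xk|\le C\sqrt{r'}s^{-3/2}\le C$.

\subsection{Two planar inequalities}
The first is the coercivity of Arnold's form at the Gaussian
\cite[Proposition 4.5]{GS24}; see also \cite{GSA}. If $\|v\|_W<\infty$, then
\begin{equation}\label{Arn}
\cH[v]\ge c_0\|v\|_W^2-C\,\sM(v)^2,
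\end{equation}
with an absolute $c_0\in(0,\frac12)$. The second is the logarithmic Sobolev
inequality \cite[Theorem 8.14]{LL}. In our normalization, for $p>0$ and
$v\in H^1(\R^2)$,
\begin{equation}\label{LSI}
\delta_p[v]:=\frac4p\|\nabla v\|_2^2-\int v^2\log\frac{v^2}{p\|v\|_2^2}\dd\mu
-2\|v\|_2^2\ge0,
\end{equation}
with equality for $v=g^{p/2}$.

\section{Estimation of the error}\label{S3}

\subsection{The bootstrap hypothesis}
The error inside the core is measured by
\[
\eta=(f-g)\one_D,\qquad \cN=\int_D\min\{|\eta|,g^{-1/4}\eta^2\}\dd\mu .
\]
The mass and impulse missing from the core are
\[
\ell=1-\int_Df\dd\mu,\qquad J=\int_{D^c}r^2f\dd\mu,\qquad \cT=\ell+J .
\]
By (F1),
\begin{equation}\label{imp}
\int_{D^c}f\dd\mu\le\ell,\qquad 2\ve\int_D\xi_1f\dd\mu=\ell-J .
\end{equation}
Throughout this section $T\le\tau_0$, where $\tau_0$ is a small absolute
constant, and we assume
\begin{equation}\label{H}
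\cT(\tau)\le\tau,\qquad \cN(\tau)\le\tau^{7/8}\qquad\text{for }0<\tau\le T .
\end{equation}

\begin{Lemma}\label{Linf}
There is an absolute constant $K\ge1$ such that $f\le K$ for $0<\tau\le T$.
\end{Lemma}
\begin{proof}
See Appendix~\ref{App}.
\end{proof}

\begin{Lemma}\label{Lnorm}
Let $\eta^\flat=\eta\one_{\{|\eta|\le\ve^{1/4}g\}}$. Then
\[
\|\eta\|_*+\|\eta\|_2\le C\sqrt\cN,\qquad
\|\eta-\eta^\flat\|_*=o(\sqrt\cN),\qquad
\sM(\eta)\le C\cT/\ve+o(\ve).
\]
\end{Lemma}
\begin{proof}
Since $|\eta|\le K$, we have $\|\eta\|_2^2\le K\cN$. For $\Sigma\subset D$, treat
the sets $|\eta|\le g^{1/4}$ and $|\eta|>g^{1/4}$ separately to get
\[
\|\eta\one_\Sigma\|_*\le\Big(\int_\Sigma\bxi^{9/4}g^{1/4}\dd\mu\Big)^{1/2}\sqrt\cN
+C\ve^{-27/32}\cN .
\]
By \eqref{H} the last term is at most $C\ve^{1/32}\sqrt\cN$. The choice
$\Sigma=D$ gives the first bound. For $\Sigma=\{|\eta|>\ve^{1/4}g\}$ we have
$\int_\Sigma g^2\le\ve^{-1/2}\cN\le\ve^{5/4}$. The first integral then tends to
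zero, which gives the second bound.

Next, $\ip1\eta=-\ell+O(\ve^\infty)$ and $\ip{\xi_1}\eta=(\ell-J)/(2\ve)$. By
\eqref{Zdef}, $\ve\int(1+\frac\ve2\xi_1)\xi_2\,\eta\dd\mu=O(\ell)$. Since
$\int|\xi|^2|\eta|\dd\mu\le\ve^{-3/4}\|\eta\|_*=o(1)$, the third bound follows.
\end{proof}

\subsection{Energy and speed}
Let $E_D$ and $S_D$ be the integrals of $k$ and $h$ against
$f\dd\mu\otimes f\dd\mu$ over $D\times D$. Put $P=\ip{\Psi_0}\eta+\cQ[\eta]$.

\begin{Lemma}\label{Lcore}
One has
\begin{align*}
E_D&=E_0+P+\ve\ip{\psi_1}\eta+\bar k_2\tau-\frac\beta2(3\ell+J)+O(\cT)+o(\tau),\\
S_D&=E_D+\frac32-\frac32\ve\ip{\psi_1}\eta-3\bar k_2\tau+O(\beta\cT)+o(\tau).
\end{align*}
\end{Lemma}
\begin{proof}
We integrate \eqref{kexp} term by term, using \eqref{means}, \eqref{bil} and
Lemma~\ref{Lnorm}. Replacing $g\one_D$ by $g$ costs $O(\ve^\infty)$. By
\eqref{imp}, the term $\beta(1+\frac\ve2(\xi_1+\xi_1'))$ contributes
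\[
\beta(1-\ell)^2+\frac\beta2(1-\ell)(\ell-J)=\beta-\frac\beta2(3\ell+J)+o(\tau).
\]
The term $k_0$ contributes $E_0-\beta+P+O(\ell)$, and $\ve k_1$ contributes
$\ve\ip{\psi_1}\eta+O(\ve\cN)$. The remaining terms are
$O(\tau\beta\ve^{-3/4}\sK)$ on $D\times D$. In them we may replace $f\otimes f$
by $g\otimes g$, at the cost $O(\tau\beta\ve^{-3/4}\sqrt\cN)=o(\tau)$. They then
contribute $\bar k_2\tau+o(\tau)$, because $A_2$ has mean zero. The same
computation with \eqref{hexp} gives
\[
S_D=E_0+\tfrac32+P-\tfrac\ve2\ip{\psi_1}\eta-2\bar k_2\tau+O(\beta\cT)+o(\tau),
\]
and we subtract.
\end{proof}

\begin{Lemma}\label{Ltail}
One has $0\le E-E_D\le\frac\beta8(3\ell+J)+C\cT$, and
\begin{equation}\label{speed}
S=E+\frac32-\frac32\ve\ip{\psi_1}\eta-3\bar k_2\tau
+O\big((\beta+R^{-1})\cT\big)+o(\tau).
\end{equation}
\end{Lemma}
\begin{proof}
Since $k>0$, we have $0\le E-E_D\le\int_{D^c}f\Psi\dd\mu$. Let $x$ lie outside
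the core, and let $\Sigma$ be the set $|x'-x|<\ve^{1/4}/4$. The bound
$F(s)\le C+\frac12\log_+(1/s)$ gives
\[
k\le\sqrt{rr'}\Big(\frac\beta4+C+\log_+(rr')
+\one_\Sigma(x')\Big(2\beta+\log_+\frac\tau{|x-x'|}\Big)\Big).
\]
By (F1) and H\"older's inequality, $\int\sqrt{r'}\omega\dd x'\le1$. On $\Sigma$
we have $|\xi'|\ge\frac12\ve^{-3/4}$, so
$\int_\Sigma\omega\le\ell+\|\eta\|_*+O(\ve^\infty)\le C\ve^{7/8}$. Also
$\omega\le C(1+r)/\tau$ on $\Sigma$, by Lemma~\ref{Linf}. Hence
\[
\Psi(x)\le\frac\beta2\sqrt r+C(1+r^2)\le\frac\beta8(3+r^2)+C(1+r^2),
\]
which proves the first assertion.

By \eqref{hglob} and Lemma~\ref{Linf}, $\int|h(x,x')|\omega(x')\dd x'\le C\beta$.
Thus $\iint h\,\omega\,\omega=S_D+O(\beta\ell)=O(\beta)$. In \eqref{Seq}, the
integral on the left is $1+O(\cT)$ by \eqref{imp}, and the last integrand
vanishes on $D$. Now \eqref{speed} follows from Lemma~\ref{Lcore}.
\end{proof}

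\subsection{Sharp $L^p$ bounds}
For $1<p\le2$ define
\begin{gather*}
N_p=\int f^p\dd\mu,\qquad I_p=\frac4p\int|\nabla_{\hat\xi}f^{p/2}|^2\dd\mu,\\
\cG_p=I_p-p\,\p_pN_p-N_p\big(2-\log(pN_p)\big).
\end{gather*}
Since $|f^p-g^p|\le2K|\eta|$ on $D$, we have $pN_p=1+o(1)$ uniformly in $p$.

\begin{Lemma}\label{Lchar}
Fix $p\in(1,2]$ and $\tau\le T$, and define $p_\sigma$ by
$1-1/p_\sigma=(1-1/p)\sigma/\tau$. Then
\begin{equation}\label{char}
\frac1p\log\big(pN_p(\tau)\big)\le-\int_0^\tau(p_\sigma-1)
\frac{\cG_{p_\sigma}(\sigma)}{p_\sigma N_{p_\sigma}(\sigma)}\frac{\mathrm d\sigma}\sigma .
\end{equation}
Let $\chi_0(r)\in[0,1]$ be smooth, equal to $0$ for $r\le\frac14$ and to $1$ for
$r\ge\frac12$. Regard $v_p=\sqrt r\chi_0f^{p/2}$ as a function of
$\hat\xi\in\R^2$. Then
\begin{equation}\label{Glow}
\cG_p\ge\delta_p[v_p]+\int_Df^p\Big(\log r-\frac\tau{pr^2}\Big)\dd\mu-C\ell .
\end{equation}
For a profile supported in $D$, \eqref{Glow} holds with equality and without the
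term $C\ell$.
\end{Lemma}
\begin{proof}
By \eqref{Cas}, $\tau\p_\tau N_p\le(p-1)(N_p-I_p)$. Equivalently,
\[
\big(\tau\p_\tau+p(p-1)\p_p\big)\frac{\log(pN_p)}p\le-(p-1)\frac{\cG_p}{pN_p}.
\]
The curve $p_\sigma$ solves $\sigma\p_\sigma p_\sigma=p_\sigma(p_\sigma-1)$ and
tends to $1$ as $\sigma\to0$. Since $N_p\le K^{p-1}$, integration along this
curve gives \eqref{char}.

Let $\varpi=\sqrt r\chi_0$. As $\mathrm d\mu(\xi)=r\dd\mu(\hat\xi)$, an
integration by parts gives
\[
\|\nabla v_p\|_2^2=\int\chi_0^2|\nabla_{\hat\xi}f^{p/2}|^2\dd\mu
-\tau\int\frac{\varpi\varpi''}rf^p\dd\mu .
\]
The function $\varpi\varpi''/r$ is bounded and equals $-1/(4r^2)$ on $D$. Next,
$\|v_p\|_2^2=N_p+O(\ell)$. Finally, $f^p\log f\le Cf$ and
$\chi_0^2\log(r\chi_0^2)\ge-C$, so
\[
\int v_p^2\log v_p^2\dd\mu(\hat\xi)
=\int\chi_0^2f^p\big(p\log f+\log(r\chi_0^2)\big)\dd\mu
\ge p\,\p_pN_p+\int_Df^p\log r\dd\mu-C\ell .
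\]
Inserting these three relations in the definition of $\delta_p$ proves
\eqref{Glow}. All losses come from $D^c$.
\end{proof}

\begin{Proposition}\label{Pone}
Suppose that $\cN\le\Lambda\tau^\theta$ on $(0,T]$, with $\Lambda\ge1$ and
$\theta\in[\frac78,1]$. Then on $(0,T]$,
\[
N_p\le\frac1p+C(p-1)\sqrt\Lambda\,\tau^{\frac{1+\theta}2}\quad(1<p\le2),\qquad
E\ge E_0-C\sqrt\Lambda\,\tau^{\frac{1+\theta}2}.
\]
\end{Proposition}
\begin{proof}
On $D$ we have $\log r=\ve\xi_1+O(\tau|\xi|^2)$, and $g^p$ is even. Hence
\eqref{Glow}, \eqref{LSI} and Lemma~\ref{Lnorm} give
$\cG_p\ge-C(\tau+\ve\sqrt\cN)$. The first bound follows from \eqref{char},
because $p_\sigma\le p$. By \eqref{Ediss},
\begin{equation}\label{Eode}
\tau(E-E_0)'=\frac12-\int r^2f^2\dd\mu
=\frac12-N_2-2\ve\int_D\xi_1(f^2-g^2)\dd\mu+O(\cT).
\end{equation}
The right side is at least $-C\sqrt\Lambda\,\tau^{(1+\theta)/2}$. Moreover
$E-E_0\to0$ as $\tau\to0$, by Lemmas~\ref{Lcore} and~\ref{Ltail}. Integration
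gives the second bound.
\end{proof}

\subsection{The energy--Casimir inequality}
For $v\ge0$ let
\[
\Phi(v)=\int_0^1\Phi_s(v)\dd s,\qquad
\Phi_s(v)=\frac1s\Big(\frac{v^{1+s}}{1+s}-v\Big).
\]
Each $\Phi_s$ is convex, and
\[
\Phi'(g)=\int_0^1\frac{e^{-sa}-1}s\dd s=\Psi_0,\qquad
\Phi''(v)=\int_0^1v^{s-1}\dd s,\qquad \Phi''(g)=W .
\]
Define $b=\Phi(f)-\Phi(g)-\Phi'(g)(f-g)\ge0$ and $\cB=\int_Db\dd\mu$.

\begin{Lemma}\label{Lcoer}
One has
\[
\cB\ge c\,\cN,\qquad \tfrac12\|\eta^\flat\|_W^2\le(1+\ve^{1/4})\cB,\qquad
\cQ[\eta]=\cQ[\eta^\flat]+o(\cN),\qquad \cB-\cQ[\eta]\ge c\,\cB-C\tau .
\]
\end{Lemma}
\begin{proof}
Since $\Phi''$ decreases, $b\ge\frac12\Phi''(\max\{f,g\})\eta^2$. Also
$\Phi''(K)\ge1/K$, and $\Phi''(v)\ge\frac12v^{-1/2}$ for $v\le1$. Therefore
$b\ge cg^{-1/4}\eta^2$ if $a\le8$ or $f\le g^{1/2}$. If $a>8$ and $f>g^{1/2}$, we
keep only the exponents $s\in[4/a,8/a]$ and obtain
\[
b\ge f\int_{4/a}^{8/a}\Big(\frac{f^s}2-g^s\Big)\frac{\mathrm ds}s
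\ge f\int_{4/a}^{8/a}\Big(\frac{e^{-sa/2}}2-e^{-sa}\Big)\frac{\mathrm ds}s
\ge cf\ge c|\eta| .
\]
This proves the first bound. The second holds because $v\Phi''(v)$ increases, so
that $\Phi''((1+\ve^{1/4})g)\ge W/(1+\ve^{1/4})$. The third follows from
$\cQ[\eta]-\cQ[\eta^\flat]=\frac12\ip{\eta-\eta^\flat}{U(\eta+\eta^\flat)}$,
\eqref{bil} and Lemma~\ref{Lnorm}. That lemma also gives
$\sM(\eta^\flat)^2\le C\tau+o(\cN)$. So \eqref{Arn} yields
\[
\cQ[\eta]\le(1-2c_0)(1+\ve^{1/4})\cB+C\tau+o(\cN),
\]
and the last bound follows.
\end{proof}

\begin{Proposition}\label{Pmaster}
Let $\displaystyle\cC=\int_{1+\ve/\beta}^2\frac{N_p-1/p}{p(p-1)}\dd p$. Then
\begin{equation}\label{master}
\cB-\cQ[\eta]-\ve\ip{\psi_1}\eta+\frac\beta9\,\cT+(E-E_0)
\le\cC+\bar k_2\tau+o(\tau+\cN).
\end{equation}
\end{Proposition}
\begin{proof}
We have $P=\int_D(\Phi(f)-\Phi(g))\dd\mu-\cB+\cQ[\eta]$. By Lemmas~\ref{Lcore}
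and~\ref{Ltail},
\begin{equation}\label{m1}
\begin{split}
\cB-\cQ[\eta]-\ve\ip{\psi_1}\eta&+\frac\beta8(9\ell+3J)+(E-E_0)\\
&\le\int_D\big(\Phi(f)-\Phi(g)\big)\dd\mu+\bar k_2\tau+C\cT+o(\tau).
\end{split}
\end{equation}
For $s\ge\ve/\beta$ and $p=1+s$ we use
\[
\int_D\big(\Phi_s(f)-\Phi_s(g)\big)\dd\mu
\le\frac1s\Big(\frac{N_p-1/p}p+\ell+O(\ve^\infty)\Big).
\]
For $s<\ve/\beta$ we argue pointwise. Where $f\ge g$, we have
$\Phi_s(f)-\Phi_s(g)\le\Phi_s'(K)\eta\le K|\eta|$. Where $f<g$, we have
$|\eta|\le g$, and convexity on $[0,g]$ gives
$\Phi_s(f)-\Phi_s(g)\le-|\eta|\Phi_s(g)/g\le(1+a)|\eta|$. In both cases the
integral over $D$ is at most $C\sqrt\cN$. Altogether,
\[
\int_D\big(\Phi(f)-\Phi(g)\big)\dd\mu
\le\cC+(\beta+\log\beta)\ell+\frac{C\ve}\beta\sqrt\cN+O(\ve^\infty).
\]
The loss $(\beta+\log\beta)\ell+C\cT$ is absorbed by the term
$\frac\beta8(9\ell+3J)$ in \eqref{m1}, and at least $\frac\beta9\cT$ remains.
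\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S4}

\noindent\textbf{Step 1. Initialization at fixed $R$.}
By (F3), for $|Z|\le\ve$ the integral in \eqref{Zdef} equals $-Z+O_R(\tau\beta)$.
Hence $Z(\tau)=O_R(\tau\beta)$ as $\tau\to0$. On $D$ we have
\begin{equation}\label{gg}
|r^{-1}g(\hat\xi)-g(\xi)|\le C\ve\,g(\xi)^{1/2}.
\end{equation}
Together with (F3), this gives $\cN\le\int_Dg^{-1/4}\eta^2\dd\mu\le C_R\tau\beta^2$.
By (F2), $\int_{D^c}(1+r^2)f\dd\mu=O_R(\ve^\infty)$ and
\[
\frac{\mathrm d}{\mathrm d\tau}\int\chi_0\,\omega\dd x
=\int\Big(Ru_r\chi_0'+\chi_0''-\frac{\chi_0'}r\Big)\omega\dd x=O_R(\ve^\infty).
\]
Since $\int\chi_0\omega\to1$ as $\tau\to0$, we get $\cT=O_R(\ve^\infty)$. Thus
\eqref{H} holds for some $T>0$ depending on $R$.

\smallskip\noindent\textbf{Step 2. Bootstrap estimates.}
Assume \eqref{H}, and let $\cN\le\Lambda\tau^\theta$ on $(0,T]$ as in
Proposition~\ref{Pone}. That proposition bounds $\cC$ and $E_0-E$ from above. By
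\eqref{master} and Lemmas~\ref{Lnorm} and~\ref{Lcoer},
\[
\cN+\cB+\beta\cT+|E-E_0|\le C_1\sqrt\Lambda\,\tau^{\frac{1+\theta}2}
\qquad\text{on }(0,T],
\]
with an absolute $C_1\ge1$. Start from $(\Lambda,\theta)=(1,\frac78)$ and iterate
the map $(\Lambda,\theta)\mapsto(C_1\sqrt\Lambda,\frac{1+\theta}2)$. The iterates
converge to $(C_1^2,1)$. Therefore
\begin{equation}\label{key}
\cN+\cB+\beta\cT+|E-E_0|\le C\tau,\qquad N_p\le\frac1p+C(p-1)\tau .
\end{equation}
If $\tau_0$ is small, this improves both inequalities in \eqref{H} by a factor
$2$. As $\cN$ and $\cT$ are continuous, \eqref{H} and \eqref{key} hold on
$(0,\tau_0]$ for every $R>0$.

\smallskip\noindent\textbf{Step 3. Upper bounds.}
We keep the rescaled units. For $\tau\le\tau_0$, \eqref{gg}, \eqref{speed} and
\eqref{key} give
\[
\Err(\tau,Z)\le\|\eta\|_*+\ell+C\ve\le C\ve,\qquad
\big|S-E_0-\tfrac32\big|\le C(1+R^{-1})\tau .
\]
If $R\ge1$, take $\bar z=Z$ on $(0,\tau_0]$ and continue it so that
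$\dot{\bar z}-V$ is constant afterwards. If $R<1$, then
$|Z-z_{\rm KS}|\le C\tau^2$ on $(0,\tau_0]$, and we take $\bar z=z_{\rm KS}$.
Since $\Err\le2$ always, \eqref{T1b} and the upper bound in \eqref{T1a} follow.

\smallskip\noindent\textbf{Step 4. Lower bound.}
We test $\omega$ and $G=G_\tau(r-1,z-z_1)$ against bounded functions of $r$
alone, so the value of $z_1$ plays no role. First let
$\phi=\max\{-\rho,\min\{\xi_1,\rho\}\}$. By \eqref{imp} and \eqref{key},
\[
\Big|\int\phi\,\omega\dd x\Big|\le|\ip{\xi_1}\eta|+\rho^{-1/8}\|\eta\|_*+\rho\ell
\le C\ve\big(\beta^{-1}+\rho^{-1/8}+\rho\ve\big).
\]
Since $\xi_1=\hat\xi_1+\frac\ve2\hat\xi_1^2$, dominated convergence gives
\[
\lim_{\ve\to0}\frac1\ve\int_\HH\phi\,G\dd x=\frac12\int_{|\xi_1|<\rho}\xi_1^2g\dd\mu .
\]
The right side tends to $1$ as $\rho\to\infty$. Fixing $\rho$ large, we obtain
$\Err\ge\ve/(2\rho)$ for $\tau\le\tau_1$, with $\tau_1$ absolute.

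For $\tau\ge\tau_1$ take $\phi=\min\{r^2,\rho\}$, so that $\int\phi\,\omega\le1$.
Jensen's inequality gives $\int_\HH r^2G>1$ for every $\tau>0$. Also
$\int_\HH\phi\,G\to\rho/2$ as $\tau\to\infty$. By monotone convergence and
compactness of $[\tau_1,\infty]$, there are absolute $\rho,c>0$ such that
$\int_\HH\phi\,G\ge1+c$ for all $\tau\ge\tau_1$. Hence $\Err\ge c/\rho$. \qed

\section{Second-order expansion}\label{S5}

From now on $R\ge1$, and $o(\cdot)$ refers to $\ve+R^{-1}\to0$. We use
\eqref{key} freely. In particular $\cT=o(\tau)$, $\sM(\eta)=o(\ve)$ and
$\|\eta^\flat\|_W\le C\ve$.

\subsection{The first corrector}
Define
\[
\eta_*=\Big(\frac14\xi_1^3+\frac12d(a)\xi_1\Big)g,\qquad
\teta=\frac\eta\ve-\eta_* .
\]
The function $d$ and its derivatives grow at most polynomially. We have
\begin{equation}\label{mom}
\ip{\xi_1g^{p-1}}{\eta_*}=\frac3{p^3}+\int_0^\infty a\,d(a)e^{-pa}\dd a .
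\end{equation}
Hence $\sM(\eta_*)=0$ by \eqref{ddef}, and $4\ip{\xi_1g}{\eta_*}=j_*$. The cubic
term of $\eta_*$ only reflects the change of coordinates. Indeed, on $D$,
\begin{equation}\label{hat}
(g+\ve\eta_*)(\xi)=\Big[\Big(1+\frac\ve2d(a)\xi_1\Big)g\Big](\hat\xi)+O(\tau g^{1/2}).
\end{equation}

\begin{Lemma}\label{Lcorr}
One has $-\Delta(W\eta_*)=\eta_*-2\xi_1\p_2^2\Psi_0$, and $(W-U)\eta_*-\psi_1$ is
a constant multiple of $\xi_1$.
\end{Lemma}
\begin{proof}
Let $\phi=\p_1\Psi_0=-m\xi_1/(2a)$. Then
$\eta_*=-(\frac12\xi_1^2+d)\p_1g$ and $W\eta_*=-(\frac12\xi_1^2+d)\phi$. Using
$\Delta\Psi_0=-g$, we find
\[
-\Delta(W\eta_*)-\eta_*+2\xi_1\p_2^2\Psi_0
=-2\xi_1g+\phi+2\nabla d\cdot\nabla\phi+\phi\Delta d .
\]
Multiplied by $\phi$, the right side becomes
$\xi_1^2|\xi|^{-2}\big(4mm'+m^2/a+(m^2d')'\big)$. This vanishes by \eqref{ddef}.

For $v\in C_c^\infty$, the function $2\int kv\dd\mu$ solves the elliptic equation
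in \eqref{feq} with right side $v$. Insert \eqref{kexp}, collect the terms of
order $\ve$ in the sense of distributions, and let $v\to g$. This gives
$\Delta\psi_1=2\xi_1\p_2^2\Psi_0$. Hence $(W-U)\eta_*-\psi_1$ is harmonic. It is
odd in $\xi_1$ and $O(\bxi^{9/8})$, since $d=O(a\log a)$ at infinity. So it is a
multiple of $\xi_1$.
\end{proof}

\subsection{Averaging in time}
Let $\cX$ be the space of continuous functions on $\R^2$, odd in $\xi_1$, with
finite norm $\sup\bxi^{-9/8}|\phi|$.

\begin{Lemma}\label{Lavg}
If $t\mapsto\phi_t$ is continuous from $[0,1]$ to $\cX$, then
$\int_0^\tau\ip{\phi_{\sigma/\tau}}{\teta(\sigma)}\dd\sigma=o(\tau)$.
\end{Lemma}
\begin{proof}
On a fixed ball, the vorticity outside $D$ contributes $O(\beta\cT)=O(\tau)$ to
$\Psi$. Also $S=E_0+\frac32+O(\tau)$. By \eqref{kexp}, \eqref{bil} and
Lemma~\ref{Lcorr},
\[
\Psi-\ve S\xi_1=c(\tau)+\Psi_0+\ve(W\eta_*+U\teta+c_1\xi_1)+\mathcal R .
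\]
Here $c(\tau)$ does not depend on $\xi$, the constant $c_1$ is absolute, and
$\mathcal R=o(\ve)$ locally uniformly. By \eqref{feq}, Lemma~\ref{Lcorr} and
$\|\nabla^2U\teta\|_2\le C$, we have
$(\p_1^2+r^{-2}\p_2^2)\mathcal R=O(\tau)$ in $L^2_{\rm loc}$. The interior
elliptic estimate gives $\mathcal R=o(\ve)$ in $H^1_{\rm loc}$. Since
$\{\Psi_0,v\}=-\{Wv,g\}$ for every $v$, it follows that
\[
\ve^{-1}\{\Psi-\ve S\xi_1,f\}=\{(U-W)\teta+c_1\xi_1,g\}+o(1)
\qquad\text{in }\mathcal D'(\R^2).
\]

Divide the evolution equation in \eqref{feq} by $\ve R$, test it against a fixed
function in $C_c^\infty$, and average over $(0,\tau)$. The terms $\cL_\ve f$ and
$\tau\p_\tau f$ contribute $O(1/R)$. For the second of them, integrate by parts
in time and use $\|\eta\|_*\le C\ve$. Thus
$\bar\eta=\tau^{-1}\int_0^\tau\teta\dd\sigma$ satisfies
$\{(U-W)\bar\eta+c_1\xi_1,g\}\to0$ in $\mathcal D'$.

By Lemma~\ref{Lnorm}, $\bar\eta$ is the sum of a term bounded in $\|\cdot\|_W$
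and a term tending to zero in $\|\cdot\|_*$. Let $v$ be a weak limit of the first
term along a sequence with $\ve+R^{-1}\to0$. Then $\sM(v)=0$. Moreover
$(U-W)v+c_1\xi_1$ is radial, because $\{\cdot,g\}$ is a nonvanishing multiple of
the angular derivative. The part $v_o$ of $v$ that is odd in $\xi_1$ therefore
satisfies $(W-U)v_o=c_1\xi_1$ and $\sM(v_o)=0$. Pairing with $v_o$ gives
$\cH[v_o]=0$, so $v_o=0$ by \eqref{Arn}.

This proves the lemma when $\phi_t$ is constant, and hence for step functions.
The general case follows by uniform approximation, since $\|\teta\|_*\le C$.
\end{proof}

\subsection{The $L^p$ bounds to second order}
Put
\[
n(p)=-\frac p{p-1}\int_1^p\frac{s-1}{s^2}\,\gamma(s)\dd s .
\]

\begin{Proposition}\label{Ptwo}
For each $p\in(1,2]$, $N_p\le1/p+n(p)\tau+o(\tau)$. Moreover,
\begin{equation}\label{two}
\cC\le-\Big(n(2)+\int_1^2\frac{\gamma(p)}p\dd p\Big)\tau+o(\tau),\qquad
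E-E_0\ge-\big(n(2)+j_*\big)\tau+o(\tau).
\end{equation}
\end{Proposition}
\begin{proof}
We estimate the two main terms of \eqref{Glow}, uniformly in $p$.

\smallskip\noindent\textbf{Step 1. The geometric term.}
The difference $f^p-g^p-pg^{p-1}\eta$ is $O(|\eta|)$ on $D$ and $O_\rho(\eta^2)$
for $|\xi|\le\rho$. The integral over $D$ of its modulus against $|\xi|$ is
therefore at most $C_\rho\tau+C\rho^{-1/8}\ve$ for every $\rho$, hence $o(\ve)$.
We use $\log r=\ve\xi_1-\tau\xi_1^2+O(\ve^3|\xi|^3)$, the identity
$\int(\xi_1^2+1/p)g^p\dd\mu=3/p^2$ and \eqref{mom}. The result is
\begin{equation}\label{geo}
\int_Df^p\Big(\log r-\frac\tau{pr^2}\Big)\dd\mu
=\tau p\int_0^\infty a\,d(a)e^{-pa}\dd a+\tau p\ip{\xi_1g^{p-1}}\teta+o(\tau).
\end{equation}

\noindent\textbf{Step 2. The logarithmic Sobolev deficit.}
Let
\[
w_0=g^{p/2},\qquad w_1=\Big(\frac12+\frac p4d(a)\Big)\xi_1w_0,\qquad
H_p=-\frac4p\Delta+pa-4 .
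\]
Since $H_p(\xi_1w_0)=0$, integration by parts gives
\begin{equation}\label{Hw}
\ip{H_pw_1}{w_1}=\frac4p\int\xi_1^2g^p\Big|\frac p4\nabla d\Big|^2\dd\mu
=\frac p2\int_0^\infty a^2d'(a)^2e^{-pa}\dd a .
\end{equation}
Fix a radial cutoff $\chi\in C_c^\infty(\R^2;[0,1])$ equal to $1$ near $0$, and
put $w_*=\chi(\cdot/\rho)w_1$. By \eqref{hat}, on the support of $w_*$,
\begin{equation}\label{vexp}
v_p(\hat\xi)=(w_0+\ve w_1)(\hat\xi)+\frac{p\ve}2\big(g^{p/2-1}\teta\big)(\xi)
+O_\rho(\tau)\qquad\text{in }L^1 .
\end{equation}

Let $v=v_p-t\ve w_*$ with $0\le t\le1$. The derivative of $\delta_p$ at $v$ in
the direction $w_*$ is
\[
-\frac8p\ip{\Delta w_*}v-2\ip{w_*}{v\log v^2}
+\big(2\log(p\|v\|_2^2)-4\big)\ip{w_*}v .
\]
We have $p\|v\|_2^2=1+O(\ve)$. On the support of $w_*$, the function $v$ is
bounded, $w_0$ is bounded below, and $v-w_0=O_\rho(\ve)$ in $L^2$. Expand around
$w_0$. The terms containing only $w_0$ vanish by parity, so the derivative equals
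$2\ip{H_pw_*}{v-w_0}+O_\rho(\tau)$. Now integrate in $t$, apply \eqref{LSI} to
$v_p-\ve w_*$, and use \eqref{vexp}:
\[
\delta_p[v_p]\ge\tau\Big(\ip{H_pw_*}{2w_1-w_*}
+p\ip{g^{p/2-1}H_pw_*}\teta\Big)-C_\rho\ve^3 .
\]
As $\rho\to\infty$, the first scalar product tends to \eqref{Hw}, uniformly in
$p$.

\smallskip\noindent\textbf{Step 3. Integration in time.}
Let $\kappa>0$. By Steps 1 and 2, there is a continuous map
$[1,2]\ni p\mapsto\phi_p\in\cX$ such that, for small $\ve$,
\[
\frac{\cG_p}{pN_p}\ge\tau\big(\gamma(p)+\ip{\phi_p}\teta-\kappa\big).
\]
Insert this in \eqref{char}, apply Lemma~\ref{Lavg}, and let $\kappa\to0$. The
substitution $s=p_\sigma$ gives
$-\int_0^\tau(p_\sigma-1)\gamma(p_\sigma)\dd\sigma=n(p)\tau$, which proves the
bound on $N_p$.

By \eqref{key}, Fatou's lemma applies to $\cC/\tau$. With Fubini's theorem it
gives
\[
\limsup\frac\cC\tau\le\int_1^2\frac{n(p)\dd p}{p(p-1)}
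=-\int_1^2\frac{2-p}{p^2}\gamma(p)\dd p=-n(2)-\int_1^2\frac{\gamma(p)}p\dd p .
\]
Finally, $\int|\xi|\eta^2\dd\mu\le C\ve^{5/4}$, so \eqref{Eode} yields
$(E-E_0)'\ge-n(2)-j_*-4\ip{\xi_1g}\teta+o(1)$. Integrate and use
Lemma~\ref{Lavg} again.
\end{proof}

\subsection{Matching of the constants}
The next identity shows that the bounds \eqref{two} leave no room in
\eqref{master}.

\begin{Lemma}\label{Lmatch}
The number $e_*=\bar k_2+\frac12\ip{\psi_1}{\eta_*}$ equals
$\int_1^2\gamma(p)p^{-1}\dd p-j_*$.
\end{Lemma}
\begin{proof}
In this proof $f$ denotes the explicit profile
$\chi(\ve^{1/8}\xi)^4(g+\ve\eta_*)$, and $\Psi,N_p,I_p,\cG_p,E_D,S_D$ are formed
from it. For small $\ve$ it is nonnegative and supported in $D$. It has
$\cN=O(\tau)$ and $\cT=O(\ve^\infty)$, and it satisfies \eqref{imp} up to
$O(\ve^\infty)$. So the computation of Lemma~\ref{Lcore} applies to it. We
evaluate $\ip\Psi{\cL_\ve f}$ in two ways.

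First, integrate by parts and use the elliptic equation for $\Psi$ together with
\eqref{hk}:
\begin{equation}\label{way1}
\ip\Psi{\cL_\ve f}=-\int r^2f^2\dd\mu+\frac13(S_D-E_D)
=\frac12-N_2-(j_*+e_*)\tau+o(\tau).
\end{equation}

Second, where the cutoff equals $1$, \eqref{kexp} and Lemma~\ref{Lcorr} show that
$\Psi-\Phi'(f)$ is an affine function of $\xi_1$ with coefficients $O(\beta)$, up
to an error $O(\tau\beta\bxi^C)$. The remaining region contributes
$O(\ve^\infty)$ to the pairing with $\cL_\ve f$, because
$|\Phi'(f)|\le|\log f|$ there. Furthermore $\cL_\ve f=O(\ve g^{1/2})$,
$\ip1{\cL_\ve f}=0$ and $\ip{\xi_1}{\cL_\ve f}=-\frac12\ip{\xi_1}f=O(\ve^\infty)$.
Hence $\ip\Psi{\cL_\ve f}=\ip{\Phi'(f)}{\cL_\ve f}+o(\tau)$. From
$p\ip{f^{p-1}}{\cL_\ve f}=(p-1)(N_p-I_p)$ we get
\[
\ip{\Phi'(f)}{\cL_\ve f}=\int_1^2\frac{N_p-I_p}p\dd p
=-\int_1^2\Big(\frac{\cG_p}p+\p_pN_p+\frac{pN_p(1-\log(pN_p))}{p^2}\Big)\dd p .
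\]
By parity $pN_p=1+O(\tau)$, so $pN_p(1-\log(pN_p))=1+O(\tau^2)$.

It remains to expand $\cG_p$. For the present profile,
$v_p=w_0+\ve w_1+O(\tau\bxi^Cw_0)$, and the same holds for first derivatives. The
functional $\delta_p$ and its first variation vanish at $w_0$. Its second-order
term in an odd direction $w$ is $\ip{H_pw}w$, as computed above. Thus
$\delta_p[v_p]=\tau\ip{H_pw_1}{w_1}+o(\tau)$. The equality case of \eqref{Glow},
with \eqref{geo} and \eqref{Hw}, gives $\cG_p=\gamma(p)\tau+o(\tau)$ uniformly in
$p$. Therefore
\[
\ip\Psi{\cL_\ve f}=\frac12-N_2-\tau\int_1^2\frac{\gamma(p)}p\dd p+o(\tau).
\]
Comparison with \eqref{way1} proves the lemma.
\end{proof}

\section{Proofs of Theorem~\ref{T2} and Corollary~\ref{C3}}

\begin{proof}[Proof of Theorem~\ref{T2}]
By Lemmas~\ref{Lnorm}, \ref{Lcoer} and~\ref{Lcorr}, and since
$\sM(\eta^\flat)=o(\ve)$,
\begin{align*}
\cB-\cQ[\eta]-\ve\ip{\psi_1}\eta
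&\ge\cH[\eta^\flat]-\ve\ip{\psi_1}{\eta^\flat}+o(\tau)\\
&=\cH[\eta^\flat-\ve\eta_*]-\frac\tau2\ip{\psi_1}{\eta_*}+o(\tau).
\end{align*}
Insert this in \eqref{master}. Using \eqref{Arn}, the bound on $\cC$ in
\eqref{two} and Lemma~\ref{Lmatch}, we obtain
\[
c_0\|\eta^\flat-\ve\eta_*\|_W^2+\frac\beta9\,\cT
+\big[E-E_0+(n(2)+j_*)\tau\big]\le o(\tau).
\]
By \eqref{two}, the bracket is bounded below by $o(\tau)$. Hence all three terms
are $o(\tau)$. In particular $\|\eta-\ve\eta_*\|_*=o(\ve)$. Together with
\eqref{hat} and $\omega\dd x=rf\dd\mu(\hat\xi)$, this gives \eqref{T2b}. By
\eqref{speed},
\[
S=E_0+\frac32-\big(n(2)+j_*+3e_*\big)\tau+o(\tau).
\]
Lemma~\ref{Lmatch} gives
\[
n(2)+j_*+3e_*=\int_1^2\Big(\frac3p-\frac{2(p-1)}{p^2}\Big)\gamma(p)\dd p-2j_*=c_* ,
\]
which proves \eqref{T2a}. The inequality $c_*>0$ is proved in
Appendix~\ref{App}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C3}]
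In the rescaled units, the $L^1(\HH)$ distance between the Gaussians centred at
heights $\bar z$ and $z_{\rm KS}$ is comparable to
$\min\{1,|\bar z-z_{\rm KS}|/\ve\}$. By \eqref{T1b},
$|\bar z-z_{\rm KS}|\le CR\ve^4$, and the upper bound follows.

By \eqref{T2a} there is an absolute $\ve_1\in(0,1)$ such that
$|\bar z-z_{\rm KS}|\ge cR\ve^4$ whenever $\ve\le\ve_1$ and $R\ge1/\ve_1$. In
that range $\Err(t,z_{\rm KS})\ge c\min\{1,R\ve^3\}-C\ve$. Also
$\Err(t,z_{\rm KS})\ge c\ve$ by \eqref{T1a}. A suitable convex combination of
these two inequalities gives the lower bound. Outside that range,
$\min\{1,\ve+R\ve^3\}\le C\min\{1,\ve\}$, and \eqref{T1a} suffices.
\end{proof}

\appendix
\section{Auxiliary proofs}\label{App}

\subsection{Proof of Lemma~\ref{Linf}}
We use Nash's iteration \cite{Na}. Applied directly, as in \cite{FS}, it gives
$q\le C\tau^{-3/2}$. The improvement comes from the small mass near the axis.
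Measures and norms below refer to $r\dd r\dd z$, and gradients to $x$.

Fix $\tau\le T$. For $\sigma\le\tau$ let $\Sigma=\{q(\sigma)>1/\tau\}$. By (F1)
and \eqref{H}, $|\Sigma|\le\tau$ and $|\Sigma\cap\{r<\frac12\}|\le\tau^2$. Let
$\psi\ge0$ vanish outside $\Sigma$. The Sobolev inequality in $\R^3$ gives
\[
\|\psi\|_{L^3(r<1/2)}\le\tau^{1/3}\|\psi\|_{L^6}\le C\tau^{1/3}\|\nabla\psi\|_{L^2}.
\]
On $\{r>\frac12\}$, bound $\psi^{3/2}$ once by the integral of its $z$-derivative
and once by that of its $r$-derivative. This gives
\[
\|\psi\|_{L^3(r>1/2)}^3\le2\|\nabla\psi^{3/2}\|_{L^1(r>1/2)}^2
\le C\|\psi\|_{L^1(r>1/2)}\|\nabla\psi\|_{L^2}^2
\le C\tau^{2/3}\|\psi\|_{L^3(r>1/2)}\|\nabla\psi\|_{L^2}^2 .
\]
Hence $\|\psi\|_{L^3}^2\le C\tau^{2/3}\|\nabla\psi\|_{L^2}^2$. By H\"older's
inequality,
\[
\|\psi\|_{L^2}^{8/3}\le C\tau^{2/3}\|\psi\|_{L^1}^{2/3}\|\nabla\psi\|_{L^2}^2 .
\]

Let $Y_p(\sigma)=\int(q(\sigma)-1/\tau)_+^p$ for $p\ge1$. By \eqref{Cas}, $Y_p$
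is nonincreasing. The last inequality with $\psi=(q-1/\tau)_+^p$ gives
\[
Y_{2p}'\le-2\|\nabla\psi\|_{L^2}^2\le-c\,\tau^{-2/3}\,Y_{2p}^{4/3}\,Y_p^{-2/3}
\]
as long as $Y_p>0$. Integrating between the times $\sigma_j=\tau(1-2^{-j-1})$, we
get
\[
Y_{2^{j+1}}(\sigma_{j+1})\le C8^j\tau^{-1}\,Y_{2^j}(\sigma_j)^2 .
\]
Since $Y_1\le1$, iteration yields
$\sup(q(\tau)-1/\tau)_+\le\prod_{j\ge0}(C8^j/\tau)^{2^{-j-1}}\le C/\tau$. \qed

\subsection{Positivity of $c_*$}
By \eqref{ddef},
\[
-d'(a)=2+\int_0^1\frac{m(ta)^2}{m(a)^2}\frac{\mathrm dt}t .
\]
The function $am'/m=a/(e^a-1)$ decreases, so $m(ta)/m(a)$ increases with $a$.
Thus $|d'|$ increases from $|d'(0)|=\frac52$. With $d_0=d(0)$, this gives
\[
d\le d_0-\frac52a,\qquad
d+\frac a2d'^2\ge d_0+a|d'|\Big(\frac{|d'|}2-1\Big)\ge d_0+\frac58a .
\]
Hence $j_*\le d_0-1$ and $\gamma(p)\ge d_0/p+5/(4p^2)$. Therefore
\[
c_*\ge\frac54d_0+\frac{115}{96}-2(d_0-1)>3-\frac34d_0 .
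\]

Next, $\int_0^am(s)^2s^{-1}\dd s\le\frac12(1+a)m(a)^2$. Indeed, the right side
minus the left side has derivative $m\,[(1+a)e^{-a}-(1-a/2)m/a]$. This is
nonnegative because $m\le a$ and $(1+a)e^{-a}\ge(1-a/2)_+$. So
$|d'|\le\frac52+\frac a2$ and $d\ge d_0-\frac52a-\frac14a^2$. The normalization
in \eqref{ddef} then gives $-3\ge d_0-\frac{13}2$, that is, $d_0\le\frac72$.
Hence $c_*>\frac38$. \qed

\end{document}
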